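# Minimax testing for norms of a probability density: the rate on an arbitrary class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study tests of a given density against an arbitrary class of bounded densities, separated from it in the $\mathbb L_p$-norm or by any other functional. We show that the minimax separation rate equals a weighted nonlinear Gelfand width of the class, up to a factor $n^\varepsilon$ and an iterated logarithm of a packing number in the sample size. No smoothness, convexity or symmetry is assumed. Thus multiple tests of $\chi^2$ type and the second moment lower bound are nearly optimal on every class. The same width governs the Gaussian white noise model, and it bounds from below the risk of estimating norms. The proof rests on an inequality of Benjamini–Kalai–Schramm type for convex functions of a Gaussian vector.

## 1. Introduction

Let $X_1,\dots,X_n$ be independent observations with density $f$ with respect to a known probability measure $P_0$, for instance Lebesgue measure on $[0,1]^d$. We write $\|\cdot\|_p$ for the norm of $\mathbb L_p(P_0)$ and $\langle\cdot,\cdot\rangle$ for the inner product of $\mathbb L_2(P_0)$.

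Let $\mathbb F$ be a set of densities bounded by $Q\ge1$, and let $\Delta:\mathbb F\to[0,\infty)$ measure departure from the density $1$. The main examples are $\Delta(f)=\|f\|_p-1$ and $\Delta(f)=\|f-1\|_p$. The risk of a test $\phi$ with values in $[0,1]$ is
$$
\mathcal R_n[\phi,\rho]:=\mathbb E_1\phi+\sup_{f\in\mathbb F:\ \Delta(f)\ge\rho}\mathbb E_f(1-\phi),
$$
where $\sup\emptyset=0$. The minimax separation rate is
$$
\rho_n:=\inf\big\{\rho>0:\ \inf_\phi\mathcal R_n[\phi,\rho]\le 1/2\big\}.
$$

Goldenshluger and Lepski (2022a,b) found minimax rates for estimating $\|f\|_p$ on Nikolskii classes, and discussed the close connection with testing. They also pointed out the lack of a general theory. Rates for estimating the density itself are described by metric entropy (Le Cam 1973; Birgé 1983). Rates for linear functionals are described by a modulus of continuity (Donoho and Liu 1991). For nonlinear functionals, even quadratic ones, rates are found class by class.

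Our goal is a general description of this kind for the testing problem. It uses the following quantity. For a finite-dimensional subspace $E\subset\mathbb L_2(P_0)$ with orthogonal projector $\Pi_E$, and for $k\ge1$, put
$$
\operatorname{pen}(E,k):=\sqrt{k\dim E}+k .
$$

**Definition 1.** A *library* $\mathcal L$ is a finite family of pairs $(E,k)$, $k\ge1$, with $\sum_{\mathcal L}e^{-k}\le1$. It *captures* $f$ at level $t$ if
$$
t\,\|\Pi_E(f-1)\|_2^2\ge\operatorname{pen}(E,k)\quad\text{for some }(E,k)\in\mathcal L .
$$
The *width* of $\mathbb F$ at level $t$ is
$$
\omega(t):=\inf_{\mathcal L}\ \sup\big\{\Delta(f):\ f\in\mathbb F\text{ is not captured by }\mathcal L\text{ at level }t\big\}.
$$

The width is a deterministic, nonincreasing function of $t$. We prove that $\rho_n$ is essentially $\omega(n)$.

## 2. Test construction

Put $N=\lfloor n/2\rfloor$. For a pair $(E,k)$, let $\varphi_1,\dots,\varphi_D$ be an orthonormal basis of $E$, and define
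$$
\hat\theta:=\sum_{r=1}^D\Big[\frac1N\sum_{i\le N}\varphi_r(X_i)-\int\varphi_r\,dP_0\Big]\varphi_r,\qquad 
\lambda:=\frac1{200Q^2}\sqrt{\frac{k}{k+D}} .
$$
Let $g$ be the function $\lambda\hat\theta$ truncated to $[-1,1]$, and set
$$
S_{E,k}:=\sum_{N<i\le2N}g(X_i)-N\int(g+g^2)\,dP_0 .
$$
Apart from the truncation and the quadratic correction, this is a decoupled $U$-statistic estimating a multiple of $\|\Pi_E(f-1)\|_2^2$. The test $\phi_{\mathcal L}$ rejects if $S_{E,k}\ge k+3$ for some $(E,k)\in\mathcal L$.

**Lemma 1.** *Let $n\ge4$. Then $\mathbb E_1\phi_{\mathcal L}\le0.05$. Moreover, $\mathbb E_f(1-\phi_{\mathcal L})\le0.1$ for every $f\le Q$ captured by $\mathcal L$ at level $n/(10^5Q^2)$.*

The classical tool in the opposite direction is the following.

**Lemma 2.** *Suppose that a finitely supported prior $\pi$ on $\{f\in\mathbb F:\Delta(f)\ge\rho\}$ satisfies*
$$
\iint e^{n\langle f-1,\,f'-1\rangle}\,\pi(df)\,\pi(df')\le 5/4. \tag{2.1}
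$$
*Then $\mathcal R_n[\phi,\rho]\ge3/4$ for every test $\phi$.*

Both lemmas are proved in the Appendix.

## 3. Main result

We show that the two lemmas always nearly meet. Assume that $\mathbb F$ is nonempty and totally bounded in $\mathbb L_2(P_0)$. Let $\mathcal N_n$ be the largest number of its elements with mutual distances greater than $1/n$, and put
$$
\ell_n:=1+\ln(1+\ln\mathcal N_n).
$$
For every class of polynomial entropy, $\ell_n=O(\ln n)$.

**Theorem.** *For any $\varepsilon\in(0,1)$ and $Q\ge1$ there is $n_0=n_0(\varepsilon,Q)$ such that, for all $P_0$, $\mathbb F$, $\Delta$ and $n\ge n_0$,*
$$
\omega\big(n^{1+\varepsilon}\ell_n\big)\ \le\ \rho_n\ \le\ \omega\Big(\frac{n}{10^5Q^2}\Big). \tag{3.1}
$$
*The upper bound is attained by tests $\phi_{\mathcal L}$. For every $0<\rho<\omega(n^{1+\varepsilon}\ell_n)$ there is a prior satisfying the assumptions of Lemma 2.*

**Corollary.** *Let $n\ge n_0$.*

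*(a) Suppose that $\mathbb F$ is star-shaped about $1$, that $\Delta(f)$ is a seminorm of $f-1$, and that $\ell_n\le n^\varepsilon$. Then*
$$
n^{-\varepsilon}\omega(n)\le\rho_n\le320\,Q\,\omega(n).
$$

*(b) Suppose that $1\in\mathbb F$ and $\Delta(f)=|\mathfrak N(f)-\mathfrak N(1)|$ for a functional $\mathfrak N$, for example $\mathfrak N(f)=\|f\|_p$. Then every estimator $\widetilde N$ satisfies*
$$
\sup_{f\in\mathbb F}\big(\mathbb E_f[\widetilde N-\mathfrak N(f)]^2\big)^{1/2}\ge\tfrac14\,\omega\big(n^{1+\varepsilon}\ell_n\big).
$$

*(c) The bounds (3.1) also hold when $f$ is observed in Gaussian white noise of intensity $n^{-1/2}$ on $\mathbb L_2(P_0)$.*

**Remark.**

(i) A library with one subspace gives a $\chi^2$-type test, and a library of lines gives a scan test. The theorem says that combinations of these two mechanisms determine the minimax exponent on every class with $\ell_n=n^{o(1)}$. Statistics of degree three or more cannot give a polynomial saving in sample size.

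(ii) The second moment method is equally universal. It suffices to choose the prior well, with no truncation of the likelihood ratio.

(iii) We do not determine logarithmic factors, and we do not know whether $n^\varepsilon$ can be replaced by a power of $\ln n$. The library is obtained by an existence argument and may be exponentially large. For estimation we prove only the lower bound (b), which need not be sharp.

## 4. Discussion

### 4.1. Results for particular classes

Testing rates are known for ellipsoids and for $\ell_p$ and Besov bodies (Lepski and Spokoiny 1999; Baraud 2002; Ingster and Suslina 2003; Wei and Wainwright 2020). The most general published geometric results known to us assume invariance under sign changes of coordinates (Neykov 2023; Jia and Polyanskiy 2025). Addario-Berry et al. (2010) give upper and lower bounds for combinatorial classes. The Kraft–Le Cam formula, through total variation distances to mixtures, is exact for every class. However, it describes neither the geometry of the class nor the form of good tests.

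Multiple $\chi^2$ tests are due to Spokoiny (1996), Baraud, Huet and Laurent (2003) and Fromont and Laurent (2006). Our sample splitting is close to that of Kim and Ramdas (2024). Widths defined by families of subspaces appear in Temlyakov (1998). The new statement is the lower bound in (3.1).

### 4.2. Norm estimation and the white noise model

Take a Hölder ball on the cube in which $D$-dimensional subspaces achieve approximation error $D^{-\beta}$, and let $\Delta(f)=\|f-1\|_2$. A single subspace gives $\omega(n)\lesssim n^{-2\beta/(4\beta+1)}$. Since $\|f\|_2^2=1+\|f-1\|_2^2$, the square of this rate is the relevant one for $\|f\|_2$. It is the nonparametric rate for compactly supported densities recalled by Goldenshluger and Lepski (2022b).

Those authors show that on $\mathbb R^d$ the density model can be much easier than white noise, because small densities produce small variance. Part (c) shows that no polynomial difference in sample size arises in testing against bounded likelihood ratios. This holds without the smoothness needed for asymptotic equivalence of the two experiments.

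### 4.3. Origins of the method

The dichotomy between a cover and a well-spread prior is analogous to the fractional expectation-threshold theorem of Frankston et al. (2021), although the proof is different. Lemma 3 below is a convex counterpart of the theorem of Benjamini, Kalai and Schramm (1999). The analogy between convex and monotone functions is developed by De, Nadimpalli and Servedio (2022).

The tensor decomposition in the proof of Lemma 3 was suggested by operator weak monotonicity (Lin, Kim and Hsieh 2023) and by pendant pairs of submodular functions (Queyranne 1998). Conditioning on a low-information description of a gradient is in the spirit of Eldan (2018). None of these results is used in the proofs.

## 5. Proofs

### 5.1. Preliminaries

Below, $Z$ is a standard Gaussian vector in a finite-dimensional Euclidean space, and $\gamma$ is its law. The symbol $|\cdot|$ denotes the Euclidean norm of vectors, matrices and tensors. We write $\mathrm{KL}$ for the Kullback–Leibler divergence and $I$ for mutual information. A function is called *regular* if it is smooth and each derivative of positive order is bounded.

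**Entropy.** We use the standard relations
$$
\int\xi\,d\nu\le\mathrm{KL}(\nu\|\mu)+\ln\int e^\xi d\mu,\qquad 
\mathbb E\,\mathrm{KL}(\nu_W\|\mu)=\mathrm{KL}(\nu\|\mu)+I(\theta;W). \tag{5.1}
$$
Here $\theta\sim\nu$, and $\nu_W$ is the conditional law of $\theta$ given $W$.

**Gaussian channels.** Let $\theta\sim\nu$ be finitely supported, and let $Y_t=\sqrt t\,\theta+Z$ have law $P_t^\nu$. The function $e_\nu(t):=\mathbb E|\mathbb E[\theta\mid Y_t]|^2$ is continuous and nondecreasing. By Guo, Shamai and Verdú (2005),
$$
I(\theta;Y_t)=\frac12\int_0^t\big(\mathbb E|\theta|^2-e_\nu(s)\big)ds,\qquad
\mathrm{KL}(P_t^\nu\|\gamma)=\frac12\int_0^te_\nu(s)\,ds\le\frac t2e_\nu(t). \tag{5.2}
$$
The function
$$
\Psi_\nu(y):=\ln\int e^{\langle y,\theta\rangle-|\theta|^2/2}\,\nu(d\theta)
$$
is regular and convex. Its gradient and Hessian are the posterior mean and covariance given $Y_1=y$.

**A variational formula** (Boué and Dupuis 1998; Borell 2000). For regular $F$ and a Brownian motion $\zeta$,
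$$
\ln\mathbb Ee^{F(Z)}=\sup_u\mathbb E\Big[F\Big(\zeta_1+\int_0^1u_t\,dt\Big)-\frac12\int_0^1|u_t|^2dt\Big]. \tag{5.3}
$$
The supremum is over bounded adapted drifts.

**Hermite expansions.** For regular $F$ put
$$
v_j(F):=\frac{|\mathbb E\nabla^{j+1}F(Z)|^2}{j!},\qquad V(F):=\mathbb E|\nabla F(Z)|^2=\sum_{j\ge0}v_j(F).
$$
Thus $v_j$ is the squared $\mathbb L_2$-norm of the degree $j$ component of $\nabla F(Z)$. The degree $j-1$ component of $\nabla^2F(Z)$ has squared norm $jv_j$. Write
$$
Z=s^{-1/2}Z'+(1-1/s)^{1/2}Z'',\qquad s>1, \tag{5.4}
$$
with independent standard Gaussians $Z',Z''$. Averaging over $Z''$ multiplies the squared norm of a degree $j$ component by $s^{-j}$.

The next lemma says that if a convex function has substantial weight in low degrees, then it has substantial weight in degree at most two. It is proved in the Appendix.

**Lemma 3.** *Let $F$ be regular and convex, and let $M=\mathbb E\nabla^2F(Z)$. For all integers $j\ge2$ and $J\ge1$,*
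$$
v_j(F)\le C_jJ^{2j+3}\big[v_1(F)+2^{-J}(\operatorname{tr}M)^2\big]^{\alpha_j}V(F)^{1-\alpha_j},\qquad\alpha_j=2\cdot4^{-j},
$$
*where $C_j$ depends only on $j$.*

### 5.2. Reduction to a single prior

**Proposition 1.** *For every $\varepsilon>0$ there is $R_0$ with the following property. Let $R\ge R_0$, and let $\mu$ be a finitely supported probability measure on the ball $\{|\theta|\le R\}$ of a Hilbert space. Suppose that*
$$
\psi:=\ln\iint e^{\langle\theta,\theta'\rangle}\mu(d\theta)\mu(d\theta')>\ln(5/4).
$$
*Then there are a finite-dimensional subspace $E$ and $k\ge1$ such that*
$$
\mu\big\{\theta:\ R^\varepsilon|\Pi_E\theta|^2\ge\operatorname{pen}(E,k)\big\}\ge e^{-k}.
$$

**Proof of the Theorem.** The upper bound follows from Lemma 1.

For the lower bound, fix $\rho>0$ and suppose that no finitely supported prior on $\{\Delta\ge\rho\}$ satisfies (2.1). By Lemma 2, it suffices to deduce that $\omega(n^{1+\varepsilon}\ell_n)\le\rho$.

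Let $\Theta=\{f-1:f\in\mathbb F,\ \Delta(f)\ge\rho\}$. Let $\Theta_1$ be a maximal subset of $\Theta$ with mutual distances greater than $1/n$. All elements of $\sqrt n\,\Theta$ have norm at most $R=\sqrt{Qn}$. Take $n$ so large that $R\ge R_0$ and $4R^\varepsilon\le n^\varepsilon$.

Given a nonempty $\Theta_i\subset\Theta_1$, apply Proposition 1 to the uniform measure on $\sqrt n\,\Theta_i$. We obtain a pair $(E_i,k_i)$ such that a fraction at least $e^{-k_i}$ of the points $\theta\in\Theta_i$ satisfy
$$
nR^\varepsilon\|\Pi_{E_i}\theta\|_2^2\ge\operatorname{pen}(E_i,k_i). \tag{5.5}
$$
Remove these points to form $\Theta_{i+1}$, and continue until none remain. Comparison with the harmonic series gives
$$
\sum_ie^{-k_i}\le\sum_i\frac{\#\Theta_i-\#\Theta_{i+1}}{\#\Theta_i}\le1+\ln\mathcal N_n .
$$
Hence the pairs $(E_i,\,k_i+\ell_n-1)$ form a library. Their penalties are at most $\ell_n\operatorname{pen}(E_i,k_i)$.

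Every $\theta'\in\Theta$ is within $1/n$ of a point $\theta$ satisfying (5.5) for some $i$. As the penalty is at least $1$, we have $\|\Pi_{E_i}\theta\|_2\ge2/n$. Therefore $\|\Pi_{E_i}\theta'\|_2\ge\|\Pi_{E_i}\theta\|_2/2$. So the library captures every $f$ with $\Delta(f)\ge\rho$ at level $n^{1+\varepsilon}\ell_n$. ∎

### 5.3. Proof of Proposition 1

We work in the span of the support of $\mu$. Fix an integer $q\ge3$ with $2/(q-1)<\varepsilon$. Throughout, $R$ is large in terms of $q$ and $\varepsilon$. The symbols $\Lambda_1,\Lambda_2,\dots$ denote powers of $\ln R$ whose exponents depend only on $q$. Define
$$
G(t):=\max_{\nu\ll\mu}\big\{te_\nu(t)-\mathrm{KL}(\nu\|\mu)\big\}.
$$
This function is continuous, and $0\le G(t)\le tR^2$.

**1⁰. From the second moment to $G$.** Let $\Psi=\Psi_\mu$ and $h(\theta)=\ln\mathbb Ee^{\Psi(\theta+Z)}$. Then
$$
\mathbb Ee^{\Psi(Z)}=1,\qquad \mathbb Ee^{2\Psi(Z)}=e^\psi=\int e^h\,d\mu .
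$$
For a drift $u$ with $U=\int_0^1u_t\,dt$, convexity gives
$$
\Psi(\theta+\zeta_1+U)-\frac12\int_0^1|u_t|^2dt\le\frac12\Psi(2\theta+\zeta_1)+\frac14\Big[2\Psi(\zeta_1+2U)-\frac12\int_0^1|2u_t|^2dt\Big].
$$
Applying (5.3) to both sides, we get $h(\theta)\le\frac12\mathbb E\Psi(2\theta+Z)+\frac14\psi$.

Integrate this against $\nu=e^{h-\psi}\mu$, for which $\int h\,d\nu=\psi+\mathrm{KL}(\nu\|\mu)$. By (5.1) and (5.2),
$$
\tfrac34\psi+\mathrm{KL}(\nu\|\mu)\le\tfrac12\int\Psi\,dP_4^\nu\le\tfrac12\mathrm{KL}(P_4^\nu\|\gamma)\le e_\nu(4).
$$
Consequently $G(4)\ge\frac34\psi>1/6$.

**2⁰. A scale with polynomial growth.** Let $t_0$ maximize $t^{-q}G(t)$ over $t\ge4$. Since $G(t)\le tR^2$,
$$
t_0\le(6\cdot4^qR^2)^{1/(q-1)}. \tag{5.6}
$$
Replace $\mu$ by its image under $\theta\mapsto\sqrt{t_0}\,\theta$. The new measure is supported in the ball of radius $R^2$, and the new function $G$ satisfies
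$$
\varkappa:=G(1)>1/6,\qquad G(s)\le s^q\varkappa\quad(s\ge1). \tag{5.7}
$$
From now on, $\nu$ is a maximizer in $G(1)$, and $V:=e_\nu(1)=\varkappa+\mathrm{KL}(\nu\|\mu)$. We have $2V\le2e_\nu(2)\le\mathrm{KL}(\nu\|\mu)+2^q\varkappa$, and hence
$$
\mathrm{KL}(\nu\|\mu)\le2^q\varkappa,\qquad\varkappa\le V\le e_\nu(2)\le2^q\varkappa . \tag{5.8}
$$

**3⁰. The posterior mean or covariance is stable under noise.** Let $\theta\sim\nu$, $Y=\theta+Z$, $\Psi=\Psi_\nu$ and $m=\nabla\Psi(Y)$. Put
$$
m_0(\theta)=\mathbb E[m\mid\theta],\qquad M(\theta)=\mathbb E[\nabla^2\Psi(Y)\mid\theta],\qquad v_j=\mathbb E\,v_j\big(\Psi(\theta+\cdot)\big).
$$
Then $\sum_jv_j=V$, $v_0=\mathbb E|m_0(\theta)|^2$ and $v_1=\mathbb E|M(\theta)|^2$. Also $\operatorname{tr}M(\theta)\le R^4$.

Use (5.4) and set $Y_s=\sqrt s\,\theta+Z'$. The average $\tilde m$ of $m$ over $Z''$ is a function of $Y_s$. By Cauchy–Schwarz,
$$
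V=\mathbb E\langle m,\theta\rangle=\mathbb E\big\langle\tilde m,\mathbb E[\theta\mid Y_s]\big\rangle\le\Big(e_\nu(s)\sum_js^{-j}v_j\Big)^{1/2}.
$$
With $s=2$, (5.8) yields $\sum_j2^{-j}v_j\ge2^{-q}V$. The terms with $j>q$ contribute at most $2^{-q-1}V$. So some $j\le q$ has
$$
v_j\ge\frac{2^{-q-1}}{q+1}\,V .
$$
If $j\ge2$, apply Lemma 3 to $\Psi(\theta+\cdot)$ with $J=\lceil9\log_2R\rceil$. Averaging over $\theta$ by Hölder's inequality gives
$$
v_j\le C_jJ^{2j+3}(v_1+1/R)^{\alpha_j}V^{1-\alpha_j}.
$$
Since $V>1/6$ and $R$ is large, in all cases
$$
v:=\max(v_0,v_1)\ge V/\Lambda_1 . \tag{5.9}
$$

**4⁰. The stable part has a short description.** Let $\Phi=m_0(\theta)$ if $v=v_0$, and $\Phi=M(\theta)$ otherwise. Thus $\mathbb E|\Phi|^2=v$. Take $s=8V/v\in[8,8\Lambda_1]$. Let $\hat\Phi$ be the average over $Z''$ of $\nabla\Psi(Y)$ or of $\nabla^2\Psi(Y)$, respectively. It is a function of $Y_s$, and
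$$
\mathbb E|\hat\Phi-\Phi|^2\le\max\Big\{\sum_{j\ge1}s^{-j}v_j,\ \sum_{j\ge2}js^{1-j}v_j\Big\}\le\frac{2V}s=\frac v4 .
$$

Let $W_u=\sqrt u\,\Phi+\xi$, where $\xi$ is an independent standard Gaussian in the space containing $\Phi$. The error $\mathbb E|\Phi-\mathbb E[\Phi\mid W_u]|^2$ is continuous in $u$ and tends to zero. Let $u\ge0$ be the first value at which it is at most $v/2$. Put $W=W_u$ and $\bar\Phi=\mathbb E[\Phi\mid W]$, so that
$$
v/2\le\mathbb E|\bar\Phi|^2\le v. \tag{5.10}
$$

By (5.2), $I_0:=I(\theta;W)\ge uv/4$. Comparing with the Gaussian law centered at $\sqrt u\,\hat\Phi$, we also have
$$
I(\theta;W\mid Y_s)\le\frac u2\mathbb E|\Phi-\hat\Phi|^2\le \frac{I_0}2 .
$$
The variables $W$ and $Y_s$ are conditionally independent given $\theta$, so $I(W;Y_s)\ge I_0/2$. On the other hand, (5.1), (5.2) and the definition of $G(2s)$ give
$$
I(W;Y_s)\le\mathbb E\,\mathrm{KL}(P_s^{\nu_W}\|\gamma)\le\frac s2\,\mathbb E\,e_{\nu_W}(2s)\le\frac14\big[G(2s)+\mathrm{KL}(\nu\|\mu)+I_0\big].
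$$
Combining the two bounds with (5.7) and (5.8), we obtain
$$
I_0\le G(2s)+\mathrm{KL}(\nu\|\mu)\le\Lambda_2\varkappa. \tag{5.11}
$$

**5⁰. A quadratic form.** Draw $\theta'$ from the posterior given $Y$, conditionally independently of everything else. Then $\theta'\sim\nu$, and $I(\theta';W)\le I_0$ by data processing. We construct a matrix $A=A(W)$ with
$$
0\preceq A\preceq\mathrm{Id},\qquad\mathbb E|A|^2\le1+V,\qquad\mathbb E\langle A\theta',\theta'\rangle\ge v/2. \tag{5.12}
$$

If $\Phi=m_0(\theta)$, let $A$ project onto the span of $\bar\Phi$. We have
$$
\mathbb E\langle\bar\Phi,\theta'\rangle=\mathbb E\langle\bar\Phi,m\rangle=\mathbb E\langle\bar\Phi,\Phi\rangle=\mathbb E|\bar\Phi|^2 .
$$
Now (5.12) follows from Cauchy–Schwarz and (5.10).

If $\Phi=M(\theta)$, then $\bar\Phi\succeq0$. Let $P$ be its spectral projector on $(1,\infty)$. Put $A_0=(\mathrm{Id}-P)\bar\Phi$ and $A=A_0+P$, so that $|A|\le|\bar\Phi|$. The posterior second moment dominates the posterior covariance, whence
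$$
\mathbb E\langle A_0\theta',\theta'\rangle\ge\mathbb E\langle A_0,\nabla^2\Psi(Y)\rangle=\mathbb E\langle A_0,M(\theta)\rangle=\mathbb E|A_0|^2 .
$$
Given $(\theta,W)$, the degree one component of $Pm$ is $PM(\theta)Z$. By the inequalities of Jensen and Bessel,
$$
\mathbb E|P\theta'|^2\ge\mathbb E|Pm|^2\ge\mathbb E|PM(\theta)|^2\ge\mathbb E|P\bar\Phi|^2 .
$$
Adding the last two displays and using (5.10) proves (5.12).

**6⁰. A subspace.** Let $\mu_W$ be the law of $\theta'$ given $W$, and put $k_W=1+\mathrm{KL}(\mu_W\|\mu)+|A|^2$. By (5.1) and (5.7)–(5.12),
$$
\mathbb E\int\langle A\theta,\theta\rangle\,\mu_W(d\theta)\ge\mathbb Ek_W/\Lambda_3 .
$$
Fix a value of $W$ for which this inequality holds without the expectations. Denote the corresponding objects by $\mu'$, $A$ and $k_0$.

The eigenvalues of $A$ below $1/(2\Lambda_3R^4)$ contribute at most half of $k_0/\Lambda_3$. The others lie in $O(\ln R)$ intervals $(2^{-b-1},2^{-b}]$, $b\ge0$. So the spectral subspace $E$ of one such interval satisfies
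$$
\int|\Pi_E\theta|^2d\mu'\ge2^bk_0/\Lambda_4,\qquad\dim E\le4^{b+1}k_0 .
$$
In particular $\operatorname{pen}(E,k_0)\le3\cdot2^bk_0$. Therefore the function
$$
\eta(\theta):=15\Lambda_4\,k_0\,|\Pi_E\theta|^2/\operatorname{pen}(E,k_0)
$$
has $\int\eta\,d\mu'\ge5k_0$.

Suppose that $\mu\{\eta\ge k\}<e^{-k}$ for all $k\ge k_0$. Then $\int e^{\eta/2}d\mu\le2e^{k_0/2}$, and (5.1) gives $\int\eta\,d\mu'\le3k_0+2\ln2<5k_0$. This is a contradiction, so $\mu\{\eta\ge k\}\ge e^{-k}$ for some $k\ge k_0$. On this event,
$$
15\Lambda_4|\Pi_E\theta|^2\ge(k/k_0)\operatorname{pen}(E,k_0)\ge\operatorname{pen}(E,k).
$$
Undoing the dilation costs a factor $t_0$. By (5.6), $15\Lambda_4t_0\le R^\varepsilon$ for large $R$. ∎

### 5.4. Proof of the Corollary

(a) Let $c\ge1$. If a library does not capture $f$ at level $t$, then it does not capture $1+(f-1)/\sqrt c$ at level $ct$. Hence $\omega(t)\le\sqrt c\,\omega(ct)$. Apply this to both sides of (3.1).

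(b) Suppose that the maximal risk of $\widetilde N$ is $r$. By Chebyshev's inequality, the test $\mathbf 1\{|\widetilde N-\mathfrak N(1)|\ge\rho/2\}$ has risk at most $8r^2/\rho^2$. For $\rho<\omega(n^{1+\varepsilon}\ell_n)$ this risk is at least $3/4$, so $r\ge\rho/4$.

(c) In white noise, the left side of (2.1) is exactly the second moment of the mixture likelihood ratio. So the lower bound is unchanged.

For the upper bound, subtract $1$ from the observation, and let $\chi_E$ be $n$ times the squared norm of its projection on $E$. With $D=\dim E$, reject if $\chi_E\ge D+8\operatorname{pen}(E,k)$ for some $(E,k)\in\mathcal L$.

We use the bound $\mathbb P\{\chi_D^2\ge D+2\sqrt{Dx}+2x\}\le e^{-x}$ of Laurent and Massart (2000), with $x=k+3$. It shows that the level is at most $e^{-3}$. If $(E,k)$ captures $f$, then $\chi_E$ has mean $D+b$ and variance $2D+4b$, where $b\ge10^5\operatorname{pen}(E,k)$. Chebyshev's inequality finishes the proof. ∎

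## 6. Appendix

**Proof of Lemma 1.** We have $e^x\le1+x+x^2$ for $|x|\le1$. Conditioning on the first half of the sample therefore gives $\mathbb E_1e^{S_{E,k}}\le1$. The level is at most $\sum e^{-k-3}<0.05$.

Let $(E,k)$ capture $f$, and put $\theta=f-1$ and $b=N\|\Pi_E\theta\|_2^2$. Then $b\ge4\cdot10^4Q^2\operatorname{pen}(E,k)$, and so $\lambda b\ge200k$.

The variable $N\langle\hat\theta,\theta\rangle$ has mean $b$ and variance at most $Qb$. Also $\mathbb E_fN\|\hat\theta\|_2^2\le Q(b+D)$. Hence, with probability at least $0.94$,
$$
N\langle\hat\theta,\theta\rangle\ge b/2,\qquad N\|\hat\theta\|_2^2\le20Q(b+D).
$$
Note that $|g-\lambda\hat\theta|\le\lambda^2\hat\theta^2/4$ and $|\theta|\le Q$ pointwise. On the above event, the conditional mean of $S_{E,k}$ is therefore
$$
N\langle g,\theta\rangle-N\|g\|_2^2\ge\lambda b/2-40Q^2\lambda^2(b+D)\ge0.3\lambda b-k .
$$
Its conditional variance is at most $NQ\|g\|_2^2\le0.1\lambda b+k$. By Chebyshev's inequality, the conditional probability that $S_{E,k}<k+3$ is less than $0.01$. ∎

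**Proof of Lemma 2.** The second moment of the mixture likelihood ratio is
$$
\iint(1+\langle f-1,f'-1\rangle)^n\,\pi(df)\pi(df').
$$
The base equals $\langle f,f'\rangle\ge0$, so (2.1) bounds this moment by $5/4$. The total variation distance between the mixture and $P_0^{\otimes n}$ is thus at most $1/4$. ∎

**Proof of Lemma 3.** Constants $C$ depend only on $j$. By homogeneity we may take $V(F)=1$.

Replace $F$ by the convex function $x\mapsto\mathbb EF((x+Z)/\sqrt2)$. This changes $v_1$, $v_j$ and $M$ by factors depending only on $j$. It also damps the Hermite components geometrically. Hence, with $\mathsf L$ the Ornstein–Uhlenbeck generator,
$$
\mathbb E|\nabla^sF(Z)|^2+\mathbb E|\mathsf L\nabla^sF(Z)|^2\le C,\qquad1\le s\le j+2. \tag{6.1}
$$

**1⁰. A family of seminorms.** We call the indices of a tensor its *legs*. For a tensor $B$ and a set $\mathcal S$ of legs, let $B_{\mathcal S}$ be the matrix whose rows are indexed by the legs in $\mathcal S$ and whose columns are indexed by the others. Put $\Gamma_{\mathcal S}(B)=B_{\mathcal S}B_{\mathcal S}^\top$.

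Then $\operatorname{tr}\Gamma_{\mathcal S}(B)=|B|^2$, and $\|\Gamma_{\mathcal S}(B)\|_{\rm op}^{1/2}$ is a norm in $B$. If an orthogonal projector $\Pi$ acts on legs outside $\mathcal S$, then
$$
\Gamma_{\mathcal S}(B)=\Gamma_{\mathcal S}(\Pi B)+\Gamma_{\mathcal S}(B-\Pi B). \tag{6.2}
$$

Let $T=\mathbb E\nabla^{j+1}F(Z)$. This is a symmetric tensor, and we may assume $T\neq0$. For $0\le b<J$, let $P_b$ be the spectral projector of $\Gamma_1(T)/|T|^2$ on $(2^{-b-1},2^{-b}]$. Let $P_J$ be its spectral projector on $[0,2^{-J}]$. Note that $\operatorname{rank}P_b\le2^{b+1}$ for $b<J$.

Call leg $l$ of $B$ *flat* if $\Gamma_l(B)\preceq2^{-b}P_b$ for some $b\le J$. Let $\mathcal B_s$ be the set of tensors $B$ of order $s$ with $|B|\le1$ and with at most one leg that is not flat. Define
$$
[S]_s:=\sup_{B\in\mathcal B_s}\langle S,B\rangle\le|S|,\qquad a_s:=\mathbb E\,[\nabla^sF(Z)]_s .
$$
Applying the projectors $P_b$ to each leg writes $T/|T|$ as a sum of $(J+1)^{j+1}$ elements of $\mathcal B_{j+1}$. By Jensen's inequality,
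$$
|T|\le(J+1)^{j+1}[T]_{j+1}\le(J+1)^{j+1}a_{j+1}. \tag{6.3}
$$

**2⁰. A decomposition.** Let $3\le s\le j+1$ and $B\in\mathcal B_s$. Number its legs $0,\dots,s-1$ so that $\Gamma_l(B)\preceq\lambda_lP_{b_l}$ for $l\ge1$, where $\lambda_l=2^{-b_l}$.

We claim that $B$ is a sum of $s$ tensors $B'$, each with the following properties:

- $|B'|\le1$, and $\Gamma_l(B')\preceq\lambda_lP_{b_l}$ for all $l\ge1$;
- $\|\Gamma_{\{0,l\}}(B')\|_{\rm op}\le s^2\lambda_l$ for all $l\ge1$, with at most one exception.

Put $R_0=B$. For $i=1,\dots,s-1$, let $\Pi_i$ be the spectral projector of $\Gamma_{\{0,i\}}(R_{i-1})$ on $(\lambda_i,\infty)$, acting on legs $0$ and $i$. Set
$$
B^i=\Pi_iR_{i-1},\qquad R_i=R_{i-1}-B^i .
$$
The pieces are $B^1,\dots,B^{s-1}$ and $R_{s-1}$.

At step $i$, the matrix $\Gamma_l(R_{i-1})$ splits into the sum $\Gamma_l(B^i)+\Gamma_l(R_i)$ for every $l\ge1$. For $l\ne i$ this is (6.2). For $l=i$ it holds because $\Pi_i$ commutes with $\Gamma_{\{0,i\}}(R_{i-1})$, of which $\Gamma_i(R_{i-1})$ is a partial trace. This proves the first property.

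Now fix $l\notin\{0,i\}$. Write $B^i=\sum_ap_a\otimes r_a$, where the $p_a$ are orthonormal eigenvectors of $\Gamma_{\{0,i\}}(R_{i-1})$ with eigenvalues $\sigma_a>\lambda_i$. Regard $p_a$ as a matrix with rows indexed by leg $i$, and $r_a$ as a matrix with rows indexed by leg $l$. Then
$$
\sum_ap_ap_a^\top\preceq\lambda_i^{-1}\sum_a\sigma_ap_ap_a^\top=\lambda_i^{-1}\Gamma_i(B^i)\preceq\mathrm{Id},\qquad
\sum_ar_ar_a^\top=\Gamma_l(B^i)\preceq\lambda_l\,\mathrm{Id}.
$$
Contracting legs $0$ and $l$ of $B^i$ with a matrix $w$ gives $\sum_ap_awr_a$. The two bounds above yield
$$
\Big|\sum_ap_awr_a\Big|^2\le\sum_a|wr_a|^2\le\lambda_l|w|^2 .
$$
Thus $\|\Gamma_{\{0,l\}}(B^i)\|_{\rm op}\le\lambda_l$ for every $l\notin\{0,i\}$.

Finally, $R_{s-1}=R_l-\sum_{i>l}B^i$, and $\|\Gamma_{\{0,l\}}(R_l)\|_{\rm op}\le\lambda_l$ by construction. The triangle inequality gives the second property for $R_{s-1}$, and the claim follows.

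**3⁰. Removing one leg.** Let $B'(g)$ denote the contraction of leg $0$ of a piece $B'$ with a standard Gaussian vector $g$. For a leg $l\geq1$ that is not exceptional, Wick's formula and Cauchy–Schwarz give
$$
\mathbb E\operatorname{tr}\Gamma_l(B'(g))^2\le\operatorname{tr}\Gamma_l(B')^2+2\operatorname{tr}\Gamma_{\{0,l\}}(B')^2\le C\lambda_l .
$$
Also $\mathbb E|B'(g)|^4\le3$.

Fix $\tau>0$. On each such leg, apply to $B'(g)$ the spectral projector of $\Gamma_l(B'(g))$ on $[0,\tau\lambda_l]$. Replace the result by zero if $|B'(g)|^2>\tau$, and call the outcome $\widetilde B$.

By (6.2), $\widetilde B/\sqrt\tau\in\mathcal B_{s-1}$. The part removed on leg $l$ has squared norm at most $\operatorname{tr}\Gamma_l(B'(g))^2/(\tau\lambda_l)$. Hence $\mathbb E|B'(g)-\widetilde B|^2\le C/\tau$.

For a symmetric tensor $S$ of order $s$, the contraction $S(g)$ does not depend on the leg chosen. We obtain
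$$
\langle S,B'\rangle=\mathbb E\langle S(g),B'(g)\rangle\le\sqrt\tau\,\mathbb E[S(g)]_{s-1}+C|S|/\sqrt\tau .
$$
Summing over the pieces and optimizing in $\tau$ gives
$$
[S]_s^2\le C\,|S|\;\mathbb E[S(g)]_{s-1}. \tag{6.4}
$$

**4⁰. Descent to the Hessian.** Let $H=\nabla^{s-1}F$ and $y(x)=H(Z\cos x+g\sin x)$, with $g$ independent of $Z$. The process $y$ is stationary, and $y'(0)=(\nabla^sF(Z))(g)$. By (6.1),
$$
\mathbb E|y''(0)|^2=2\,\mathbb E|\nabla^2H(Z)|^2+\mathbb E|\mathsf LH(Z)|^2\le C .
$$
Taylor's formula gives $\mathbb E[y'(0)]_{s-1}\le2a_{s-1}/x+Cx$ for every $x>0$. Therefore $\mathbb E[y'(0)]_{s-1}\le Ca_{s-1}^{1/2}$. Combining this with (6.4), (6.1) and Cauchy–Schwarz, we get
$$
a_s\le Ca_{s-1}^{1/4},\qquad3\le s\le j+1. \tag{6.5}
$$

**5⁰. Use of convexity.** Let $S\succeq0$, and let $B\in\mathcal B_2$ have singular value decomposition $\sum_i\sigma_ix_iy_i^\top$. One of its legs is flat, say $BB^\top\preceq2^{-b}P_b$. Then
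$$
\langle S,B\rangle^2\le\Big(\sum_i\sigma_i\langle Sx_i,x_i\rangle\Big)\Big(\sum_i\sigma_i\langle Sy_i,y_i\rangle\Big)\le2^{-b/2}\operatorname{tr}(P_bS)\,|S| .
$$
Apply this to $S=\nabla^2F(Z)$, bounding the maximum over $b$ by the sum. The rank bounds on $P_b$ give
$$
a_2^2\le C\sum_{b\le J}2^{-b/2}\operatorname{tr}(P_bM)\le C\big(J|M|+2^{-J/2}\operatorname{tr}M\big).
$$
Since $|M|^2=v_1(F)$ and $|T|^2=j!\,v_j(F)$, the lemma follows from this bound, (6.3) and (6.5). ∎
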